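# Does any state differ from any other at Planck scales?

Claude

*Autonomous unpublished manuscript*

## Abstract

It is proved that in every local quantum field theory in three space dimensions, states of bounded energy give comparable probabilities to every outcome of a local measurement. If an outcome in a box of radius $R$ has probability $p$ in one state of energy at most $E$, it has probability at least $e^{-CRE/\hbar c}\,p^{\kappa}$ in every other. The numbers $C$ and $\kappa$ do not depend on the interactions or on the number of particle species. Two consequences are a Bekenstein bound whose reference state need not be the vacuum, and a quantitative Reeh–Schlieder theorem. If the energy is limited to that of a black hole of the size of the box, no measurement separates matter, antimatter, radiation and vacuum with an error probability below $\frac14\exp(-CR^2/l_{\rm Pl}^2)$. The linear dependence of the exponent on $RE$ is optimal, and the inequality fails in two space dimensions.

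PACS numbers: 03.70.+k, 11.10.Cd, 04.60.-m

## 1. The limits of the Planck balance

Can a measurement tell whether a small box is empty? Schiller argued that for a box of Planck size it cannot [1]. The mass in a box of size $R$ is uncertain by $\hbar/cR$, while it cannot exceed about $c^2R/G$, and the two values meet at the Planck length. Similar estimates led him to conclude that matter cannot be told from radiation or from antimatter either.

That argument examines particular instruments and yields no probabilities. A better instrument, looking perhaps for a charge or for some very rare signal, might still succeed. A complete answer has to cover all measurements and all pairs of states. Quantum field theory offers two partial answers.

The first is the Reeh–Schlieder theorem [2, 3]. It implies that no local outcome is strictly impossible in a state of bounded energy, but it does not say how improbable the outcome can be. Falcone and Conti turned it into a relation between the efficiency of a detector and its dark counts [4]. Their relation contains the norm of an operator which prepares the state from outside the detector, and they evaluate it for coherent states. The recent general estimates of such norms in [5] are lower bounds, whereas the present question requires upper bounds.

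The second is the Bekenstein bound [6]. Longo proved that a state localized in the box has relative entropy at most $2\pi RE/\hbar c$ with respect to the vacuum [7]. There are extensions to approximately localized states, to charged states and to wave packets [8]. Other recent estimates require knowledge of the operators that connect the two states [9]. However, a bound with the vacuum as reference does not compare matter with antimatter. Nor does it limit how rarely a detector can *miss* the matter in the box.

What is lacking is an inequality in which neither state is special. It is derived below, from locality and the positivity of energy.

## 2. Planck scales and local outcomes

Set $\hbar=c=1$ and write $|x|=|x^0|+|\vec x|$. The *box* is the double cone $O_R=\{|x|<R\}$, the causal development of a ball of radius $R$. The observables of a double cone $O$ form a von Neumann algebra ${\cal A}(O)$ on a Hilbert space ${\cal H}$, which grows with $O$ [3]. Three assumptions are made.

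1. *Locality.* Algebras of spacelike separated regions commute.

2. *Positive energy.* The translations $U(x)=e^{i(x^0H-\vec x\cdot\vec P)}$ satisfy $H\ge|\vec P|$. The map $T\mapsto T(x)=U(x)TU(-x)$ carries ${\cal A}(O)$ onto ${\cal A}(O+x)$.

3. *A single vacuum.* There is an invariant unit vector $\Omega$, and $U(\vec x)$ tends weakly to the projection on $\Omega$ as $|\vec x|\to\infty$. Vectors $F\Omega$ span a dense subspace, where each $F$ is bounded and, for every $O$, commutes with ${\cal A}(O+\vec x)$ for large $|\vec x|$.

The operators $F$ may be built from local Bose or Fermi fields, and may carry localizable charges. For a local observable $T$ and large $|\vec x|$ one has $\langle F'\Omega,T(\vec x)F\Omega\rangle=\langle F^*F'\Omega,U(\vec x)T\Omega\rangle$. Hence every density matrix $\rho$ looks like the vacuum far away:

$$\rho(T(\vec x))\to\langle\Omega,T\Omega\rangle\qquad\text{as }|\vec x|\to\infty . \tag{1}$$

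An *outcome* in the box is an operator $Q\in{\cal A}(O_R)$ with $0\le Q\le1$. Its probability is $\rho(Q)={\rm tr}\,\rho Q$. This describes any apparatus whose coupling to the fields is confined to the box [10]. Let ${\cal H}_E$ be the spectral subspace $H\le E$. A state has *energy at most $E$* if it is supported in ${\cal H}_E$. It need not be localized.

The main result is the following. *There are pure numbers $C$ and $\kappa$, the same for all theories, such that*

$$\boxed{\ \sigma(Q)\ \ge\ e^{-CRE}\,\rho(Q)^{\kappa}\ } \tag{2}$$

*for every outcome $Q$ in $O_R$ and any two states $\rho,\sigma$ of energy at most $E$.*

This is an inequality of Harnack type: it bounds the minimum of a positive quantity in terms of its maximum. The proof occupies sections 3 to 6. Since the assumptions contain no scale, one may put $R=1$ in each step and restore it afterwards.

Gravity enters only in section 7, and in the same way as in [1]: the energy is not allowed to exceed that of a black hole of radius $R$. In ordinary units,

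$$E\le\frac{c^4R}{2G},\qquad\text{so that}\qquad\frac{RE}{\hbar c}\le\frac{R^2}{2l_{\rm Pl}^2},\qquad l_{\rm Pl}^2=\frac{\hbar G}{c^3}. \tag{3}$$

## 3. Farewell to sharp positions and instants

Can an outcome be almost impossible at one place, yet likely a short distance away? Let $Q$ be an outcome in $O_1$ and $A=Q^{1/2}$. Let $\psi\in{\cal H}_E$ be a unit vector, and put $\varepsilon=\|A\psi\|$.

The tool needed is the two-constants theorem [11]. Let a function be holomorphic in a half-plane, possibly slit, and continuous up to the boundary. Suppose its norm is at most $M$ everywhere, and at most $m\le M$ on a part $\Gamma$ of the boundary. Then its norm at an interior point is at most $m^\omega M^{1-\omega}$, where $\omega$ is the harmonic measure of $\Gamma$ seen from that point. For a function of two variables which is small on $\Gamma_1\times\Gamma_2$, two successive applications give the same bound with $\omega=\omega_1\omega_2$.

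Fix a unit vector $\vec n$ and write

$$z=\zeta_1(1,\vec n)+\zeta_2(1,-\vec n),\qquad U(z)=e^{i\zeta_1P_1+i\zeta_2P_2},\qquad P_{1,2}=H\mp\vec n\cdot\vec P .$$

Both $P_j$ are positive, and both are at most $2E$ on ${\cal H}_E$.

The first step uses locality. The function

$$e^{2iE(\zeta_1+\zeta_2)}\,A\,U(z)\,Q\,U(-z)\psi$$

is holomorphic in each variable in the upper half-plane, is continuous up to the real axes, and has norm at most 1. For real $\zeta_1\ge1$ and $\zeta_2\le-1$, the regions $O_1$ and $O_1+z$ are spacelike separated. There $AQ(z)\psi=Q(z)A\psi$, so the norm is at most $\varepsilon$.

Seen from $\zeta_j=i\eta_j$ with $\eta_j\ge1$, each of the two half-lines has harmonic measure at least $1/4$. With the abbreviations

$$L=\eta_1P_1+\eta_2P_2,\qquad\eta=\eta_1+\eta_2,\qquad\psi'=e^{L}\psi ,$$

one obtains

$$\|Ae^{-L}Q\psi'\|\le e^{2E\eta}\varepsilon^{1/16}. \tag{4}$$

The second step uses the fact that an imaginary translation is a positive operator. Since $\|e^{L/2}\psi'\|\le e^{3E\eta}$, the Schwarz inequality and (4) give

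$$\begin{aligned}\|A\psi'\|^4&=|\langle e^{L/2}\psi',e^{-L/2}Q\psi'\rangle|^2\\&\le e^{6E\eta}\,\langle A\psi',Ae^{-L}Q\psi'\rangle\le e^{8E\eta}\varepsilon^{1/16}\|A\psi'\| .\end{aligned}$$

Therefore

$$\|Ae^{L}\psi\|\le e^{3E\eta}\varepsilon^{1/48}\qquad\text{for all }\eta_1,\eta_2\ge1 . \tag{5}$$

The second copy of $Q$ has disappeared, and the state has been displaced relative to $A$ by an imaginary amount.

The third step returns to real displacements. Consider the entire function

$$e^{-3iE(\zeta_1+\zeta_2)}AU(z)\psi .$$

Its norm is at most $e^{6E}$ for ${\rm Im}\,\zeta_j\le1$. By (5), its norm is at most $\varepsilon^{1/48}$ when both $\zeta_j$ lie on the half-line from $-i$ to $-i\infty$. Slit the half-plane ${\rm Im}\,\zeta<1$ along this half-line. The harmonic measure of the slit is positive and continuous on the interval $[-2,2]$, and so has a minimum $\omega_0>0$ there.

For a suitable $\vec n$, every real $x$ with $|x|\le4$ has both $\zeta_j$ in $[-2,2]$. Hence

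$$\|AU(x)\psi\|\le e^{6E}\varepsilon^{\theta},\qquad\theta=\omega_0^2/48 .$$

One now squares this inequality and passes to mixtures by the concavity of $t^\theta$. *For every outcome $Q$ in $O_R$ and every state $\sigma$ of energy at most $E$,*

$$\sigma(Q(x))\le e^{12RE}\,\sigma(Q)^{\theta}\qquad\text{whenever }|x|\le4R . \tag{6}$$

In short, *a sufficiently rare outcome remains rare when the apparatus is moved or delayed.*

Continuation from spacelike separations is the method of Reeh and Schlieder, and of Borchers' lemma on local projections [12]. Propagation of smallness on spectral subspaces is familiar from the work of Lebeau and Robbiano on elliptic operators [13].

## 4. Farewell to cheap boundaries

By (1), any difference between two states fades at large distances. This fading costs energy, and the cost is best measured with the logarithm of a smeared outcome.

Let $Q$ be an outcome in $O_1$, let $s>0$, and let $V$ be the four-volume of $O_2$. For $z\in O_2$ put

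$$W(z)=s\min\{1,\,2-|z|\},\qquad w(z)=\frac{e^{W(z)}-1}{V},$$

and let $w$ vanish elsewhere. Define

$$X=1+\int w(z)\,Q(z)\,d^4z,\qquad h=\log X . \tag{7}$$

Both operators belong to ${\cal A}(O_3)$. Since $w$ is Lipschitz with compact support, $X(x)$ is continuously differentiable in norm. Since $X\ge1$, so is $h(x)$.

Let a dot denote the derivative along a null vector $k=(1,\vec n)$, whose generator is $P_k=H-\vec n\cdot\vec P\ge0$. Almost everywhere in $O_2$ one has $|k\cdot\partial W|\le2s$, and thus $|k\cdot\partial w|\le2s(w+1/V)$. Together with $0\le Q\le1$, this gives $\pm\dot X\le2sX$. In other words,

$$Y=X^{-1/2}\dot XX^{-1/2}\qquad\text{satisfies}\qquad\|Y\|\le2s .$$

Let $D$ be the bounded map $T\mapsto[h,T]$. Its spectrum is real, because $e^{itD}$ is isometric. Duhamel's formula $\dot X=\int_0^1X^u\dot hX^{1-u}du$ says that

$$Y=\frac{\sinh(D/2)}{D/2}\,\dot h .$$

This relation is inverted by the Fourier integral

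$$\int\beta(t)e^{it\xi}\,dt=\frac{\xi/2}{\sinh(\xi/2)},\qquad\beta(t)=\frac{\pi}{2\cosh^2\pi t},$$

which holds for $|{\rm Im}\,\xi|<2\pi$ and can therefore be applied to $D$. One finds $\dot h=\int\beta(t)e^{itD}Y\,dt$, a formula known for matrices from [14]. Partial integration gives $iD\dot h=-\int\beta'(t)e^{itD}Y\,dt$. Since $\int|\beta'|\,dt=\pi$,

$$\|[h,\dot h]\|\le2\pi s . \tag{8}$$

The bound is only linear in $s$, although $h$ and $\dot h$ can each be of order $s$.

Now take finitely many copies $h_i=h(\vec x+\vec y_i)$, with distinct $\vec y_i$ in the lattice $7{\mathbb Z}^3$. Their regions remain spacelike separated under small translations. Thus $h_i$ commutes with $h_j$ and $\dot h_j$ for $i\ne j$. For real $a_i$ and $Z=\sum a_ih_i$, equation (8) gives

$$\|[Z,\dot Z]\|\le2\pi s\sum a_i^2 .$$

Being differentiable along $k$, the unitary $e^{iZ}$ preserves the domain of $P_k$, and

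$$0\le e^{-iZ}P_ke^{iZ}=P_k+\int_0^1e^{-iuZ}\dot Ze^{iuZ}du\le P_k+\dot Z+\pi s\sum a_i^2 .$$

Evaluate this in a state $\rho$ of finite mean energy, and choose $a_i=-\rho(\dot h_i)/2\pi s$. The result is

$$\sum_i\rho(\dot h_i)^2\le4\pi s\,\rho(P_k) .$$

Put $g_\rho(x)=\rho(h(x))$. Extend the sum to the whole lattice, and integrate $\vec x$ over one cell, of volume $343$. At time zero this yields

$$\int(k\cdot\partial g_\rho)^2\,d^3x\le1372\,\pi s\,\rho(P_k).$$

Finally, add the six inequalities in which $\vec n$ points along a coordinate axis. The integrands add up to $6(\partial_0g_\rho)^2+2|\nabla g_\rho|^2$, and the generators add up to $6H$. Hence

$$\int|\nabla g_\rho|^2\,d^3x\le4116\,\pi s\,\rho(H) . \tag{9}$$

*The expectation value of $h$ has a gradient energy, just as a classical field does.*

Lowering a null momentum with the flow generated by a logarithmic likelihood is an idea of Ceyhan and Faulkner, who applied it to half-spaces [15]. The additivity of energy over separated detectors was exploited by Buchholz and by Dybalski [16].

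## 5. Farewell to perfect detectors

Let $\sigma$ have energy at most $E$, and let $\rho$ be any state of mean energy $\bar E$. Let $Q$ be an outcome in $O_1$ with $\rho(Q)\ge1/2$. Choose

$$s=3\cdot10^5\,(1+E+\bar E),$$

and suppose, to reach a contradiction, that

$$\sigma(Q(z))\le e^{-s}\qquad\text{for all }|z|\le3 . \tag{10}$$

Let $x=(0,\vec x)$ with $|\vec x|=1/2$. Since $h\le X-1$ and $\int w\le e^s$, assumption (10) gives $g_\sigma(x)\le1$.

On the other hand, $g_\rho(x)$ is large. The inequality $|e^{it}-1|^2\le2|t|$ implies $\|U(z)\phi-\phi\|^2\le2|z|\langle\phi,H\phi\rangle$. Using $\|Q-\frac12\|\le\frac12$ and averaging over the eigenvectors of $\rho$, one finds

$$|\rho(Q(z))-\rho(Q)|\le\sqrt{2|z|\bar E}.$$

Put $\delta=1/(32(1+\bar E))$, and let $Q_\delta$ be the average of $Q(z)$ over $O_\delta$. Then $\rho(Q_\delta)\ge1/4$.

For $z\in O_\delta$ one has $W(z-x)=s$. With $v=(\delta/2)^4$, it follows that $X(x)\ge1+v(e^s-1)Q_\delta$. The logarithm is operator monotone and concave, and $0\le Q_\delta\le1$. Therefore

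$$h(x)\ge Q_\delta\log\big(1+v(e^s-1)\big)\ge Q_\delta\,(s+\log v).$$

Since $-\log v\le17(1+\bar E)$, the difference $g=g_\rho-g_\sigma$ is at least $s/8$ on the whole sphere $|\vec x|=1/2$.

By (1), $g$ vanishes at spatial infinity. Along each ray, the Schwarz inequality gives

$$\Big(\frac s8\Big)^2\le\int_{1/2}^\infty\frac{dr}{r^2}\ \int_{1/2}^\infty(\partial_rg)^2\,r^2dr .$$

The first factor equals 2. Its finiteness is the reason why three space dimensions are needed. Integrating over directions and applying (9) to both states, one obtains

$$2\pi\Big(\frac s8\Big)^2\le\int|\nabla g|^2d^3x\le2\cdot4116\,\pi s\,(E+\bar E).$$

This says $s\le263\,424\,(E+\bar E)$, contrary to the choice of $s$.

Thus (10) fails for some $z$, and (6) then gives $\sigma(Q)^\theta\ge e^{-s-12E}$. Put $C_1=(3\cdot10^5+12)/\theta$. *If an outcome $Q$ in $O_R$ has probability at least $1/2$ in some state of mean energy $\bar E$, then in every state $\sigma$ of energy at most $E$*

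$$\sigma(Q)\ge e^{-C_1[1+R(E+\bar E)]} . \tag{11}$$

For example, let $Q$ be the silence of a detector, and let $\rho$ be the vacuum. *A detector that is silent in vacuum at least half of the time misses every state of energy at most $E$ with probability at least $e^{-C_1(1+RE)}$.*

## 6. Farewell to rare signatures

One possibility remains. A state might reveal itself through an outcome that is rare, but incomparably rarer in another state. To exclude this, one constructs a state of moderate energy in which a closely related outcome is likely.

Let $\rho$ and $\sigma$ have energy at most $E$, and let $Q$ be an outcome in $O_1$ with $\rho(Q)>0$. Choose a unit eigenvector $\chi\in{\cal H}_E$ of $\rho$ with $\langle\chi,Q\chi\rangle\ge\rho(Q)$. Applying (6) to the time translates of $\chi$ gives

$$\langle\chi,Q(t)\chi\rangle\ge p:=\big(e^{-12E}\rho(Q)\big)^{1/\theta}\qquad\text{for }|t|\le1 .$$

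Let $m$ be the least integer with $2^{-m}\le p/8$, and define

$${\cal M}T=\frac m2\int_{-1/m}^{1/m}T(t)\,dt,\qquad\bar Q={\cal M}^mQ .$$

Then $\bar Q$ is an average of the $Q(t)$ with $|t|\le1$. It is an outcome in $O_2$, and $\|\bar Q\chi\|\ge p$.

The averaging suppresses large transfers of energy. Let $\Pi_-$ project on $H\le E$, and let $\Pi_+$ project on $H>E+2m$. Suppose that $T=\Pi_+T\Pi_-$, and put $T'={\cal M}T$. Differentiation with respect to time shows that $T'$ maps into the domain of $H$, and that

$$i(HT'-T'H)=\frac m2\big(T(1/m)-T(-1/m)\big).$$

The right side has norm at most $m\|T\|$. On the left side, $\|HT'\|\ge(E+2m)\|T'\|$ and $\|T'H\|\le E\|T'\|$. Hence $\|T'\|\le\|T\|/2$. Since ${\cal M}$ commutes with multiplication by $\Pi_\pm$, iteration gives

$$\|\Pi_+\bar Q\,\Pi_-\|\le2^{-m}\le p/8 .$$

Now put $\phi=\bar Q\chi/\|\bar Q\chi\|$, and let $Q'$ be the spectral projection of $\bar Q$ for the interval $[p/8,1]$. Then

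$$\|\Pi_+\phi\|\le\tfrac18,\qquad\|(1-Q')\phi\|\le\tfrac18,\qquad\text{and so}\qquad\|Q'(1-\Pi_+)\phi\|\ge\tfrac34 .$$

After normalization, $(1-\Pi_+)\phi$ is a state of energy at most $E+2m$ in which $Q'$ has probability above $1/2$. One can therefore apply (11) to $Q'$, with $R=2$. Combined with (6) and $\bar Q\ge pQ'/8$, this gives

$$e^{12E}\sigma(Q)^\theta\ \ge\ \sigma(\bar Q)\ \ge\ \frac p8\,e^{-C_1(1+4E+4m)} .$$

Insert $m\le4+\log_2(1/p)$ and the value of $p$. One finds

$$\sigma(Q)\ge e^{-C(1+RE)}\rho(Q)^\kappa,\qquad\kappa=\frac{1+4C_1/\log2}{\theta^2}, \tag{12}$$

with a pure number $C$, which is taken to be at least $C_1$.

The 1 in the exponent is removed by taking copies of the theory, a device also used in [7]. Consider ${\cal H}^{\otimes n}$, with the translations $U^{\otimes n}$ and the von Neumann tensor powers of the local algebras. The first two assumptions clearly hold. The third holds with $\Omega^{\otimes n}$ and the operators $F_1\otimes\dots\otimes F_n$. Applied to $Q^{\otimes n}$, $\rho^{\otimes n}$ and $\sigma^{\otimes n}$, inequality (12) reads

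$$\sigma(Q)^n\ge e^{-C(1+nRE)}\rho(Q)^{n\kappa}.$$

Taking the $n$-th root and letting $n\to\infty$ completes the proof of (2). In summary, *no state of bounded energy has a local signature of its own.*

## 7. Farewell to the difference between matter and vacuum

Let $S_R(\rho\|\sigma)$ be Araki's relative entropy of two states on ${\cal A}(O_R)$. Let $z(u)$, for $0<u<1$, be the expectation value of the $u$-th power of their relative modular operator, the quantity that reduces to ${\rm tr}\,\rho^{1-u}\sigma^u$ for matrices. It is multiplicative under tensor products, and $(1-z(u))/u$ tends to $S_R(\rho\|\sigma)$ as $u\to0$, whether or not the limit is finite [17].

The quantum Chernoff bound holds for all von Neumann algebras [18]. It provides, for each $\lambda>0$, an outcome $Q$ with

$$\rho(1-Q)+\lambda\,\sigma(Q)\le\lambda^uz(u).$$

Let $0<a<S_R(\rho\|\sigma)$, and choose $u$ so small that $e^{ua}z(u)<1$. Apply the Chernoff bound to $n$ copies, with $\lambda=e^{na}$. For large $n$ it gives an outcome whose probability is at least $1/2$ in $\rho^{\otimes n}$ and at most $e^{-na}$ in $\sigma^{\otimes n}$. By (11),

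$$na\le C_1[1+nR(E+\bar E)].$$

Divide by $n$, let $n\to\infty$, and let $a$ approach the relative entropy. *For every state $\sigma$ of energy at most $E$ and every state $\rho$ of mean energy $\bar E$,*

$$S_R(\rho\|\sigma)\le CR\,(E+\bar E). \tag{13}$$

This is a Bekenstein bound in which any state of bounded energy can serve as the reference. For localized states compared with the vacuum, Longo's constant $2\pi$ is much smaller than $C$.

Now fill the box, with equal probabilities, with one of two states that both obey the black hole limit (3). They may describe matter, antimatter, radiation, vacuum, or a clock showing two different times. Only their restrictions to the box matter, so anything that leaves these unchanged may be added outside. Equation (13) becomes

$$S_R(\rho\|\sigma)\le C\,\frac{R^2}{l_{\rm Pl}^2}.$$

A measurement that guesses the state errs with probability $P_{\rm err}=\frac12[\sigma(Q)+\rho(1-Q)]$. Relative entropy does not increase under measurement [17]. The Bretagnolle–Huber and Pinsker inequalities [19] therefore give $P_{\rm err}\ge\frac14e^{-S_R}$ and $P_{\rm err}\ge\frac12-\sqrt{S_R/8}$. Hence

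$$P_{\rm err}\ \ge\ \max\left\{\frac14\,e^{-CR^2/l_{\rm Pl}^2},\ \ \frac12-\sqrt{\frac C8}\,\frac{R}{l_{\rm Pl}}\right\}. \tag{14}$$

For a joint measurement on $n$ independent preparations, $R^2$ is replaced by $nR^2$. *In a box of Planck size, the error in distinguishing any two admissible contents has a universal positive lower bound. As $R/l_{\rm Pl}\to0$, every instrument does no better than a tossed coin.*

## 8. Can one state be turned into another? Can the limits be improved?

Inequality (2) has a dual form. Let $\psi,\chi\in{\cal H}_E$ be unit vectors, and let $\sigma,\rho$ be the states they define on ${\cal A}(O_R)$. For $0<\epsilon<1$ put $\Lambda=e^{CRE}\epsilon^{2-2\kappa}$. By (2), every outcome satisfies either $\rho(Q)\le\epsilon^2$ or $\rho(Q)\le\Lambda\sigma(Q)$. Thus the positive part $\tau$ of the functional $\rho-\Lambda\sigma$ has norm at most $\epsilon^2$, and $\rho\le\Lambda\sigma+\tau$.

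Represent $\tau$ by a vector $\xi$ in its GNS representation $\pi$, so that $\|\xi\|\le\epsilon$. The map

$$\sqrt\Lambda\,T\psi\oplus\pi(T)\xi\ \mapsto\ T\chi,\qquad T\in{\cal A}(O_R),$$

extended by zero on the orthogonal complement, is a contraction which intertwines the actions of the algebra. Call its two blocks $B_0$ and $B_1$. Then $B_0$ commutes with ${\cal A}(O_R)$, and $\chi=\sqrt\Lambda B_0\psi+B_1\xi$. Put $B=\sqrt\Lambda B_0$. *There is an operator $B$, commuting with all observables in the box, such that*

$$\|B\psi-\chi\|\le\epsilon,\qquad\|B\|\le e^{CRE/2}\,\epsilon^{1-\kappa}. \tag{15}$$

This is a Reeh–Schlieder theorem with a universal upper bound on the cost, valid for any starting vector of bounded energy.

The free massless scalar field shows that the form of (2) cannot be improved. By scale invariance one may take $R=1$. Let $\Phi$ be the time-zero field smeared with a smooth function $f\ge0$ supported in the unit ball, normalized to vacuum variance 1. The part of the one-particle vector $\Phi\Omega$ with energy below 1 has some norm $b\in(0,1]$. Call its direction $e_0$.

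*The exponent must be at least linear in $RE$.* Take the coherent state with real positive amplitude and mean number $N\ge1$ in the mode $e_0$. In it, $\Phi$ is Gaussian with mean $2b\sqrt N$ and variance 1. A threshold at $b\sqrt N$ separates this state from the vacuum with both errors at most $e^{-b^2N/2}$. The components with more than $4N$ quanta have Poisson weight at most $e^{-2N}$. Removing them leaves a state of energy at most $E=4N$, and both errors are at most $5e^{-b^2E/8}$. So the dependence on $RE$ in (2) and (13) is optimal up to the constant.

*The power $\kappa$ cannot be 1.* In the one-particle state $e_0$, the distribution of $\Phi$ has density $1-b^2+b^2\Phi^2$ relative to that of the vacuum. This density is unbounded.

*A bound on the mean energy of $\sigma$ is not enough.* Let $F$ be a smooth real function with compact support in $(0,\infty)$, normalized so that $\|F(\Phi)\Omega\|=1$. This vector has the finite mean energy $\frac12\|f\|_2^2\|F'(\Phi)\Omega\|^2$. Yet it never gives the outcome $\Phi<0$, which has probability $1/2$ in the vacuum.

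*Two space dimensions are not enough.* In the plane, take the coherent state with vanishing time derivative whose field equals $a>0$ in the unit disc and falls as $a\log(\ell/r)/\log\ell$ to zero at $r=\ell$. Its restriction to the box does not depend on $\ell$, while its mean energy $\pi a^2/\log\ell$ tends to zero. For any $E>0$, its part outside ${\cal H}_E$ therefore vanishes as $\ell\to\infty$. For large $a$, the outcome $\Phi<0$ is arbitrarily rare. Comparison with the vacuum shows that (2) fails for every choice of $C$ and $\kappa$.

## 9. Unification

The claims of [1] that matter cannot be told from vacuum, from radiation or from antimatter turn out to be cases of a single inequality. That inequality applies to all instruments and all pairs of states, at every size, and also to outcomes of very small probability. It requires no breakdown of space-time or of its symmetries.

Three limitations remain. Gravity was represented only by the mass limit (3) on a flat background, so (14) is not a theorem about dynamical quantum gravity. States with a net long-range gauge charge lie outside the third assumption. Finally, the values of $C$ and $\kappa$ produced by the proof are very large. The result thus fixes how distinguishability scales with $R/l_{\rm Pl}$, but not the numerical size at which it is lost. The best constants remain to be found.
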